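\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,array,hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\OGr}{OGr}
\DeclareMathOperator{\LGr}{LGr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
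\newtheorem{corollary}[theorem]{Corollary}

\title{Rationality of strata of abelian differentials of small genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the birational type of the strata of holomorphic differentials with labelled zeros.
For genus $g \le 10$ we show that every component of every stratum is rational over~$\QQ$,
with the possible exception of the stratum of genus~$9$ with sixteen simple zeros.
In particular, all components of the minimal strata are rational in this range.
The statement does not extend to genus~$11$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A {\sf stratum of abelian differentials} is a moduli space of curves with a canonical divisor of prescribed multiplicities.
More precisely, if $g \ge 2$ and $\mu = (m_1,\dots,m_\ell)$ is a partition of $2g-2$ into positive integers, we set
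\begin{equation*}
\cH_g(\mu) = \Bigl\{ (C,p_1,\dots,p_\ell) \in M_{g,\ell} \Bigm| \sum m_ip_i \sim K_C \Bigr\}.
\end{equation*}
This is the coarse space of a smooth stack of pure dimension $2g-2+\ell$.
We call a component of $\cH_g(\mu)$ {\sf hyperelliptic} if its general curve is hyperelliptic.
If all $m_i$ are even, the {\sf parity} of a component is that of $h^0(C,\sum \frac{m_i}{2}p_i)$.
The components are described by the following result of Kontsevich and Zorich.

\begin{theorem}[\cite{KZ}]
\label{theorem:kz}
The only hyperelliptic components are the one with $\mu = (2g-2)$, where $p_1$ is a Weierstrass point,
and the one with $\mu = (g-1,g-1)$, where $p_1$ and~$p_2$ are conjugate.
Two non-hyperelliptic components of $\cH_g(\mu)$ differ by a renumbering of zeros of equal order,
unless all $m_i$ are even and the components have different parities.
\end{theorem}

We are interested in the rationality problem for these components.
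Barros~\cite{Bar1} and Bud~\cite{Bud} proved that they are uniruled for $g \le 9$,
and also for $g \in \{10,11\}$ and most partitions with many parts; see~\cite{CR} for a summary.
Moreover, connected strata with $3 \le g \le 6$ and $\ell \le g-1$ are unirational by~\cite{Bar1}, where the case $g \ge 7$ is left open.
For the minimal strata $\cH_g(2g-2)$, stable rationality and explicit models have been studied in genus at most~$7$ by means of Weierstrass semigroups~\cite{Bul,CF,Ste}.
In the opposite direction, the odd component of $\cH_g(2g-2)$ is of general type for $g \ge 13$, see~\cite{CCM}.

Our answer in small genus is as follows.

\begin{theorem}
\label{theorem:main}
Let $2 \le g \le 10$ and let $\mu$ be a partition of $2g-2$ into positive integers such that
\begin{itemize}
\item either $g \ne 9$,
\item or $g = 9$ and $\mu \ne (1^{16})$.
\end{itemize}
Then every irreducible component of $\cH_g(\mu)$ is defined over~$\QQ$ and is $\QQ$-rational.
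\end{theorem}

The hyperelliptic components, which include all strata of genus~$2$, cause no difficulty.
They parameterize the curves $y^2 = x^d + a_2x^{d-2} + \dots + a_d$, where $d = 2g+1$ or $d = 2g+2$, marked at infinity,
so they are open in weighted projective spaces.
The other components are treated in Theorem~\ref{theorem:not-9} for $g \ne 9$ and in Corollary~\ref{corollary:9} for $g = 9$.

For the proof we regard $\Gamma = \sum m_ip_i$ as a (usually non-reduced) hyperplane section of the canonical curve.
It is encoded by a Lagrangian subspace in a quadratic space of dimension~$2g-2$, defined up to a triangular group.
In Theorem~\ref{theorem:criterion} we reduce the problem to a bound for the dimension of the space of first order extensions of~$\Gamma$.
In~\S\ref{section:cones} we obtain this bound for $g \le 9$ when the curve is a complete intersection
of a linear space and hypersurfaces of degrees~$d_i$ in the variety $\bX \subset \PP(W)$ from the table
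\begin{equation*}
\begin{array}{|c|c|c|c|}
\hline
g & \bX & d_i & \text{bound} \\
\hline
3 & \PP^2 & 4 & 10 \\ \hline
4 & \PP^3 & 2,3 & 13 \\ \hline
5 & \PP^4 & 2,2,2 & 15 \\ \hline
6 & \Gr(2,5) \subset \PP^9 & 2 & 16 \\ \hline
7 & \OGr_+(5,10) \subset \PP^{15} & & 16 \\ \hline
8 & \Gr(2,6) \subset \PP^{14} & & 15 \\ \hline
9 & \LGr(3,6) \subset \PP^{13} & & 14 \\ \hline
\end{array}
\leqno{(\mathrm{T})}
\end{equation*}
For $g = 10$ we use a graph curve instead.
A stratum with few zeros does not dominate~$M_g$, so we have to check that its general curve is general enough for these computations.
We do this in~\S\ref{section:not-9} by degenerating to a union of two elliptic curves.

For $g = 9$ the Lagrangian subspaces that occur form only a divisor.
In Theorem~\ref{theorem:9} we project from a multiple zero and fiber this divisor into singular Pfaffian cubics or into quadrics with a distinguished point.

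The closest earlier work deals with reduced~$\Gamma$, i.e., with self-associated point sets.
The moduli space of ordered sets of this kind is rational~\cite{DO}, \cite[Corollary~8.4]{EP},
and their relation to Mukai's varieties was studied in~\cite{Pet}.
R\'ios Ortiz~\cite{RO} recently proved, using deformations of the cone,
that a general self-associated set of $18$ points extends to a unique canonical curve of genus~$10$.
Together these results give the case $\mu = (1^{18})$ of Theorem~\ref{theorem:main}.
We also deform cones, a method that goes back to Pinkham~\cite{Pin} and Wahl~\cite{Wahl97}.

\medskip

We conclude with the cases outside Theorem~\ref{theorem:main}.
We were not able to decide whether $\cH_9(1^{16})$ is rational, since our projection needs a multiple zero.
In genus~$11$ the theorem fails.
Indeed, $\cH_{11}(1^{20})$ dominates $M_{11,9}$, hence by~\cite{Muk96} it dominates the moduli space of $9$-pointed K3 surfaces of genus~$11$,
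whose Kodaira dimension is non-negative~\cite{Bar2}.

Unless another field is mentioned, we work over~$\CC$.
From now on $g \ge 3$ and $n = g-1$.

\section{A parameterization by Lagrangian subspaces}
\label{section:lagrangian}

In this section we cover a non-hyperelliptic component by a family of affine cones over a subvariety of an orthogonal Grassmannian,
and deduce a criterion of rationality.

\subsection{The statement}

The number of odd parts of~$\mu$ is even; we denote it by~$2r$.
Choose signs $\epsilon_i = \pm 1$ so that exactly $r$ of the odd parts have $\epsilon_i = -1$, and set
\begin{equation*}
A = \prod_{i=1}^\ell \CC[t_i]/(t_i^{m_i}),
\qquad
\rho(f) = \sum_{i=1}^\ell \epsilon_i \Res_{t_i = 0} \frac{f\,dt_i}{t_i^{m_i}},
\qquad
b(f,f') = \rho(ff').
\end{equation*}
The form $b$ is non-degenerate of rank~$2n$ and split over~$\QQ$.
Let $\bO = \OGr(n,A)$ be the variety of Lagrangian subspaces.
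Both of its components are defined over~$\QQ$.

Let $G \subset \GL(A)$ be the group of those maps $f \mapsto u\,\phi(f)$ that preserve $b$ up to a scalar,
where $u \in A^\times$ and $\phi$ is an algebra automorphism preserving each factor of~$A$.
We denote by $G^+ \subset G$ the subgroup that preserves the components of~$\bO$.

\begin{lemma}
\label{lemma:group}
The group $G$ preserves all ideals of~$A$, the subgroup $G(\QQ)$ is dense in~$G$, and $\dim(G) = 2n-\ell+1$.
\end{lemma}

\begin{proof}
The ideals of $A$ are products of ideals $(t_i^{k_i})$, which gives the first claim.
In particular, $G$ is triangular in the monomial basis.
Taking diagonal parts retracts $G$, with unipotent kernel, onto the group of maps $f(t_i) \mapsto u_if(\lambda_it_i)$
such that $u_i^2\lambda_i^{m_i-1}$ is independent of~$i$.
This group is generated by the signs $u_i = \pm1$ and the split torus $\lambda_i = \nu_i^2$, $u_i = c\,\nu_i^{1-m_i}$.
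This proves the density.

Given $\phi$ and $c \in \CC^\times$, there is a unique unit $w$ with $c\,\rho(\phi^{-1}(f)) = \rho(wf)$ for all~$f$.
The map $u\phi$ multiplies $b$ by~$c$ if and only if $u^2 = w$, and this equation has $2^\ell$ solutions.
Hence $\dim(G) = 1 + \sum(m_i-1)$.
\end{proof}

We say that $L \in \bO$ is {\sf admissible} if it defines an embedding $\Spec(A) \hookrightarrow \PP(L^\vee)$,
the image of $S^2L \to A$ is $\Ker(\rho)$, and $S^3L \to A$ is surjective.
This is an open condition.
We write $\Gamma_L \subset \PP(L^\vee)$ for the image of the embedding, $I_L \subset S^\bullet L$ for its ideal, and $R_L = S^\bullet L/I_L$.
The Hilbert function of $R_L$ is $(1,n,2n-1,2n,2n,\dots)$.

An {\sf extension} of $L$ is a homogeneous ideal $J \subset (S^\bullet L)[z]$, where $\deg(z) = 1$,
such that $z$ is not a zero divisor modulo~$J$ and $J + (z) = I_L + (z)$.
Equivalently, $J$ degenerates to $I_L[z]$ when $z$ is scaled to zero.
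Thus extensions form an attracting cell $\cE_L$ in the Hilbert scheme of homogeneous ideals.
This is an affine scheme with a positively graded coordinate ring, and its tangent space at the vertex $I_L[z]$ is
\begin{equation}
\label{eq:tangent}
T_L = \bigoplus_{j \ge 1} \Hom(I_L,R_L)_{-j}.
\end{equation}
We set $\tau(L) = \dim(T_L)$.
Note that $\dim(\cE_L) \le \tau(L)$, and in the case of equality the coordinate ring of $\cE_L$ is a graded polynomial ring.

The schemes $\cE_L$ are the fibers of a $G$-equivariant family~$\cE$ over the admissible locus, defined over~$\QQ$.
In addition, $\cE_L$ carries an action of the group $B_L = L^\vee \rtimes \mathbb{G}_m$ of substitutions $x \mapsto x + v(x)z$, $z \mapsto cz$.
Let $\cE^\sm \subset \cE$ be the open subset where $J$ defines a smooth curve $C \subset \PP^n$.
Such a curve is arithmetically Cohen--Macaulay of degree~$2n$ and genus~$g$, hence it is a canonical curve, and $\Gamma_L$ is its hyperplane section.
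We obtain a morphism $\pi \colon \cE^\sm \to \cH_g(\mu)$ defined over~$\QQ$.

\begin{lemma}
\label{lemma:fibers}
The image of $\pi$ is the locus of non-hyperelliptic curves.
Each non-empty fiber is a single orbit for the combined action of~$G$ and the groups~$B_L$.
A component of $\cE^\sm$ that dominates a component of $\cH_g(\mu)$ has dimension $5n+1$.
\end{lemma}

\begin{proof}
Let $C$ be non-hyperelliptic and let $\omega$ be a differential with divisor $\Gamma = \sum m_ip_i$.
Choose local coordinates with $\omega = \epsilon_it_i^{m_i}dt_i$ and trivialize $K_C$ by~$dt_i$.
The restriction map $H^0(K_C) \to A$ has kernel $\CC\omega$.
Its image $L$ is Lagrangian, because
\begin{equation}
\label{eq:residue}
b(\eta,\eta') = \sum \Res_{p_i}(\eta\eta'/\omega) = 0.
\end{equation}
By Noether's theorem $L$ is admissible, and the canonical ideal of~$C$ is an extension of~$L$ with $z = \omega$.

Assume $\pi(L,J) = \pi(L',J')$.
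An isomorphism of marked curves gives a linear map $L \oplus \CC z \to L' \oplus \CC z$ that preserves~$\CC z$ and takes $J$ to~$J'$.
On the hyperplane sections it induces a map $u\phi \colon A \to A$ taking $L$ to~$L'$.
Then $u^2\phi$ takes the image of $S^2L$ to that of $S^2L'$, i.e., it preserves $\Ker(\rho)$.
Hence $u\phi \in G$, and after applying this element the two extensions differ by an element of~$B_{L'}$.

The same argument shows that the stabilizer of $(L,J)$ is finite modulo scalars.
So the fibers have pure dimension $\dim(G) + n = 3n-\ell+1$, and it remains to add $\dim \cH_g(\mu) = 2n+\ell$.
\end{proof}

\begin{theorem}
\label{theorem:criterion}
Let $\cH \subset \cH_g(\mu)$ be a non-hyperelliptic component and let $Y$ be an irreducible component of $\cE^\sm$ dominating~$\cH$.
Let $D \subset \bO$ be the closure of the image of~$Y$ and let $\bO^+$ be the component of $\bO$ containing~$D$.
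Suppose that
\begin{enumerate}
\item\label{ass:tau} $\tau(L) \le 5n+1-\dim(D)$ for general $L \in D$, and
\item\label{ass:d} $D$ is $G^+$-invariant and defined over~$\QQ$.
\end{enumerate}
Then $\cH$ is defined over~$\QQ$ and $\QQ(\cH)$ is purely transcendental over $\QQ(D)^{G^+}$.
If, moreover, $D = \bO^+$, then $\cH$ is $\QQ$-rational.
\end{theorem}

We record the case that will be used for $g \ne 9$.

\begin{corollary}
\label{corollary:criterion}
If $\tau(L) \le 5n+1-\binom{n}{2}$ for general $L \in D$, then $D = \bO^+$ and $\cH$ is $\QQ$-rational.
\end{corollary}

\begin{proof}
The general fiber of $Y \to D$ has dimension at most $\tau(L)$.
By Lemma~\ref{lemma:fibers} we get $\dim(D) \ge \binom{n}{2} = \dim(\bO)$, so both assumptions of the theorem hold.
\end{proof}

\subsection{The proof}

Let a group $\Pi$ act on a field $K'$ and preserve a subfield~$K$.
We call the extension $K \subset K'$ {\sf triangular} if $K' = K(x_1,\dots,x_N)$ with algebraically independent $x_i$,
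and every element of~$\Pi$ takes $x_i$ to $ax_i + a'$ for some $a,a' \in K(x_1,\dots,x_{i-1})$.

\begin{lemma}[\cite{Miy}]
\label{lemma:miyata}
If $K \subset K'$ is triangular, then $(K')^\Pi$ is purely transcendental over~$K^\Pi$.
\end{lemma}

Triangular extensions will arise in the following way.
Let $K$ be the function field over~$\QQ$ of a $G^+$-invariant subvariety of~$\bO^+$.
The group $G^+(\QQ)$ acts semilinearly on the generic subspace $L$, which is a $K$-vector space.
Intersecting $L$ with a maximal chain of ideals of~$A$ we get an invariant complete flag.
The existence of such a flag is inherited by duals, direct sums, tensor products, invariant subspaces and quotients.

Consider the isotropic ideal $I = \prod (t_i^{\lceil m_i/2 \rceil}) \subset A$ of dimension $n-r$.

\begin{lemma}
\label{lemma:base}
Let $I' \subset I$ be an ideal and let $\bO'$ be a component of the variety of Lagrangian subspaces in $V = (I')^\perp/I'$.
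Then $\QQ(\bO')^{G^+}$ is purely transcendental over~$\QQ$.
\end{lemma}

\begin{proof}
If $\dim(V) \le 2$, then $\bO'$ is a point.
Otherwise, if $I' \ne I$, choose an ideal of length one $I_1 \subset I/I'$.
For $L \not\supset I_1$ let $\bar L \subset I_1^\perp/I_1$ be the image of $L \cap I_1^\perp$, and let $\tilde L \subset V$ be its preimage.
A complement to $I_1$ in $\tilde L$ lies in exactly one Lagrangian subspace other than~$\tilde L$.
So the fibers of the map
\begin{equation}
\label{eq:reduction}
L \longmapsto \bar L
\end{equation}
are torsors under $\Hom(\bar L,I_1)$.
At the generic point this vector space has an invariant complete flag, so~\eqref{eq:reduction} gives a triangular extension of function fields.
By Lemma~\ref{lemma:miyata} and induction we may assume $I' = I$.

Now $V$ has an orthogonal basis indexed by the odd parts of~$\mu$, in which the form is $\sum_1^r x_i^2 - \sum_1^r y_i^2$.
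Modulo scalars, $G$ acts through the group of all sign changes.
A general Lagrangian subspace is the graph of an orthogonal matrix, so our field is the function field of
$\{\pm1\}^r \backslash \mathrm{O}(r)/\{\pm1\}^r$.
The quotient $\mathrm{O}(r)/\{\pm1\}^r$ parameterizes ordered orthogonal decompositions into lines.
By orthogonalization it is birational to the variety of complete flags.
The remaining signs act diagonally on the big cell, and Lemma~\ref{lemma:miyata} applies once more.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:criterion}}]
By Lemma~\ref{lemma:fibers} and assumption~\eqref{ass:tau}, for general $L \in D$ the fiber of~$Y$ has dimension at least $\tau(L)$.
Hence $\cE_L$ is an affine space and this fiber is dense in it.
So $Y$ is the only component of $\cE^\sm$ whose image is a dense subset of~$D$.
By assumption~\eqref{ass:d} it is $G^+$-invariant and defined over~$\QQ$, and therefore $\cH$ is defined over~$\QQ$ too.

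Let $K = \QQ(D)$ and let $L$ be the generic point of~$D$.
Then $\QQ(Y)$ is the fraction field of the graded polynomial ring $K[\cE_L]$.
Let $\Pi$ be the group generated by $G^+(\QQ)$ and $B_L(K)$.
These groups of points are dense in $G^+$ and $B_L$, so Lemma~\ref{lemma:fibers} gives $\QQ(\cH) = \QQ(Y)^\Pi$.

By~\eqref{eq:tangent}, each graded piece of the cotangent space $T_L^\vee$ has a $G^+(\QQ)$-invariant complete flag.
Lift bases adapted to these flags to homogeneous generators $x_1,\dots,x_N$ of $K[\cE_L]$, ordered by increasing degree.
Then an element of $G^+(\QQ)$ takes $x_i$ to a multiple of $x_i$ plus a polynomial in $x_1,\dots,x_{i-1}$.
The scalings of~$z$ act diagonally, and the elements of $L^\vee \subset B_L(K)$ change $x_i$ by terms of smaller degree.
Thus $K \subset \QQ(Y)$ is triangular, and the first claim follows from Lemma~\ref{lemma:miyata}.
The second follows from Lemma~\ref{lemma:base} with $I' = 0$.
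\end{proof}

\section{Extensions of hyperplane sections}
\label{section:cones}

In this section we bound $\tau(L)$ for \emph{all} hyperplane sections of suitable canonical curves.

\subsection{An exact sequence}

Let $C \subset \PP^n$ be a smooth canonical curve with ideal~$I_C$ and normal bundle~$\cN_C$.
Denote by $\Delta_k(C)$ the cokernel of the natural map $(I_C)_k \to H^0(\cN_C^\vee(k))$.
The role of these spaces as obstruction spaces was found by Wahl~\cite{Wahl97}.

\begin{lemma}
\label{lemma:sequence}
If $\Gamma_L$ is a hyperplane section of~$C$, then for each $j$ there is an exact sequence
\begin{equation*}
0 \to H^0(\cN_C(-j-1)) \to H^0(\cN_C(-j)) \to \Hom(I_L,R_L)_{-j} \to \Delta_{j+2}(C)^\vee.
\end{equation*}
In particular, if $\Delta_k(C) = 0$ for all $k \ge 3$, then $\tau(L) = h^0(\cN_C(-1))$.
\end{lemma}

\begin{proof}
Let $R$ be the canonical ring and $M = I_C/I_C^2$.
Apply $\Hom_R(M,-)$ to the sequence $0 \to R(-1) \to R \to R_L \to 0$.
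We have $\Hom_R(M,R)_k = H^0(\cN_C(k))$ since $R$ has depth~$2$,
and $\Hom_R(M,R_L) = \Hom(I_L,R_L)$ since $I_C/zI_C = I_L$.
The canonical module of~$R$ is~$R(1)$, so by local duality $\Ext^1_R(M,R)_{-j-1}$ is dual to $H^1_{\mathfrak m}(M)_{j+2} = \Delta_{j+2}(C)$.
\end{proof}

For use in Riemann--Roch computations we note that $\cN_C$ has rank $n-1$ and degree $2n(n+2)$.

\subsection{Sections of homogeneous varieties}

Let $3 \le g \le 9$ and let $\bX \subset \PP(W)$ be as in~$(\mathrm{T})$.
By a {\sf Mukai curve} we mean a possibly singular curve $C \subset \PP^n$ which, for some linear embedding $\PP^n \subset \PP(W)$,
is a dimensionally transverse intersection of~$\bX$ with $\PP^n$ and with hypersurfaces of degrees~$d_i$.
We will need the following result.

\begin{theorem}[\cite{Muk95,Muk93,Muk10}]
\label{theorem:mukai}
The canonical model of a smooth curve is a Mukai curve if the curve has
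genus~$7$ and no $g^1_4$, or genus~$8$ and no $g^2_7$, or genus~$9$ and no~$g^1_5$.
\end{theorem}

\begin{lemma}
\label{lemma:bott}
Let $6 \le g \le 9$ and let $\cN$ be the normal bundle of $\bX \subset \PP(W)$.
\begin{enumerate}
\item The twists of $\cO$, $\cN$ and $\cN^\vee$ have no cohomology in degrees $0 < i < \dim(\bX)$.
\item $H^0(\cN(-1)) \cong W$ and $H^0(\cN(-2)) = 0$.
\item The map $(I_\bX)_k \to H^0(\cN^\vee(k))$ is surjective for $k \ge 3$, and also for $k = 2$ if $g \le 8$.
\end{enumerate}
\end{lemma}

\begin{proof}
The claim about $\cO$ is standard, and by Serre duality it is enough to prove~(1) for one of $\cN$ and~$\cN^\vee$.

For $g \le 8$ the bundle $\cN$ is irreducible.
It is $(\wedge^2\mathscr{Q})(1)$ on the Grassmannians, where $\mathscr{Q}$ is the quotient bundle,
and $\mathscr{U}(2)$ on $\OGr_+(5,10)$, where $\mathscr{U}$ is the tautological bundle.
Claims (1) and~(2) follow from Bott's theorem.
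Since $\bX$ is cut out by quadrics, the map in~(3) is non-zero for $k \ge 2$, and its target is an irreducible representation.

Let $g = 9$.
The space $W$ has an invariant symplectic form~$\Omega$, and the tangent spaces to the cone over~$\bX$ are Lagrangian.
So $\cN^\vee(2)$ is the bundle of $\mathbb{G}_m$-invariant vector fields on the punctured cone, and there is a non-split exact sequence
\begin{equation}
\label{eq:atiyah}
0 \to \cO \to \cN^\vee(2) \to T_\bX \to 0.
\end{equation}
The weight of $T_\bX^\vee(k)$, shifted by the half-sum of positive roots, is $(k+3,k+2,k-1)$.
By Bott's theorem the only intermediate cohomology of these bundles is $H^1(T_\bX^\vee) = \CC$, and they have no sections for $k \le 1$.
Dualizing~\eqref{eq:atiyah} we obtain (1) and~(2).

For $\xi \in \mathfrak{sp}_6$ the quadric $q_\xi(w) = \Omega(\xi w,w)$ contains~$\bX$, and up to a constant $dq_\xi$ is the vector field $w \mapsto \xi w$.
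So the image of the map in~(3) surjects onto the irreducible representation $H^0(T_\bX(k-2))$.
If $\xi_a$ and $\xi^a$ are dual bases for the Killing form,
then $\sum \xi_aw \otimes \xi^aw$ is a fixed non-zero multiple of $w \otimes w$ for every highest weight vector~$w$.
Therefore, for $f \in H^0(\cO(k-2))$ the field $\sum (\xi^af)\,dq_{\xi_a}$ is a non-zero multiple of $(k-2)f$ times the Euler field.
Thus for $k \ge 3$ the image also contains $H^0(\cO(k-2))$.
\end{proof}

\begin{proposition}
\label{proposition:mukai}
Mukai curves form an open subset of the Hilbert scheme of~$\PP^n$, and the space of their presentations is smooth over it.
Let $\Gamma_L$ be a hyperplane section of a smooth Mukai curve.
\begin{enumerate}
\item\label{item:tau} If $g \le 8$, then $\tau(L) \le 5n+1-\binom{n}{2}$.
\item\label{item:w} If $g \in \{7,8,9\}$, then there is an isomorphism $W \cong \cE_L$
that takes $w$ to the preimage of the cone over~$\bX$ under the map $L^\vee \oplus \CC \to W$, $(x,z) \mapsto x + zw$.
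\end{enumerate}
\end{proposition}

\begin{proof}
For a Mukai curve we have $\cN_C \cong \cN|_C \oplus \bigoplus \cO_C(d_i)$, where $\cN = 0$ for $g \le 5$.
By Lemma~\ref{lemma:bott}(1) and the Koszul complex, sections of the twists of $\cO$, $\cN$ and $\cN^\vee$ lift from $C$ to~$\bX$.

A presentation consists of a linear map $\CC^g \to W$ and forms of degrees~$d_i$ on~$\CC^g$.
Since $H^1(T_\bX) = 0$, the map $W \otimes W^\vee \to H^0(\cN)$ is surjective.
Hence the morphism from the smooth space of presentations to the Hilbert scheme is surjective on tangent spaces, so it is smooth.

Now let $C$ be smooth.
By Lemma~\ref{lemma:bott}(3) and Lemma~\ref{lemma:sequence} we have $\tau(L) = h^0(\cN_C(-1))$.
If $g \le 8$, then also $\Delta_2(C) = 0$, so by Serre duality
\begin{equation*}
h^0(\cN_C(-1)) = n(7-n) + h^0(\cN_C^\vee(2)) \le n(7-n) + \tbinom{n-1}{2} = 5n+1-\tbinom{n}{2}.
\end{equation*}

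Finally, let $g \in \{7,8,9\}$.
The cone over $\bX$ is Cohen--Macaulay, so the formula in~\eqref{item:w} defines a $\mathbb{G}_m$-equivariant morphism $W \to \cE_L$.
Its differential at the origin is the composition $W \to H^0(\cN_C(-1)) \to T_L$.
Both arrows are bijective by Lemma~\ref{lemma:bott}, the Koszul complex, and Lemma~\ref{lemma:sequence}.
Since the coordinate rings are positively graded and $W$ is smooth, the morphism is an isomorphism.
\end{proof}

\subsection{A graph curve of genus 10}

For a stable curve $C$ of genus~$10$ consider the Wahl map and the map given by partial derivatives:
\begin{equation*}
\Phi \colon \wedge^2H^0(\omega_C) \to H^0(\Omega^1_C \otimes \omega_C^2),
\qquad
\Psi \colon S^3H^0(\omega_C) \to H^0(\omega_C) \otimes H^0(\omega_C^2).
\end{equation*}
In a local trivialization $\Phi(f \wedge f') = f\,df' - f'\,df$, while $\Ker(\Psi)$ consists of the cubics singular along the canonical image.
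These are morphisms of vector bundles on the moduli stack, so the following condition is open:
\begin{equation}
\label{eq:good-10}
\Ker(\Phi) = 0 \qquad\text{and}\qquad \dim \Ker(\Psi) \le 13.
\end{equation}

\begin{proposition}
\label{proposition:10}
A smooth curve of genus~$10$ satisfying~\eqref{eq:good-10} is not hyperelliptic,
and for each of its hyperplane sections we have $\tau(L) = 10 = 5n+1-\binom{n}{2}$.
\end{proposition}

\begin{proof}
The source and the target of~$\Phi$ have dimension~$45$, so $\Phi$ is surjective.
Hence $C$ is neither hyperelliptic nor trigonal~\cite{CM}, and by Petri's theorem $I_C$ and $I_L$ are generated by quadrics.
The equality $h^0(\cN_C(-1)) = g + \operatorname{corank}(\Phi)$, see~\cite{Wahl90}, gives $h^0(\cN_C(-1)) = 10$.
The bundle $\cN_C(-1)$ is globally generated of rank~$8$.
It follows that $H^0(\cN_C(-2)) = 0$, for the multiples of a non-zero section by linear forms would exhaust $H^0(\cN_C(-1))$.

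By Riemann--Roch and Serre duality we get $h^0(\cN_C^\vee(3)) = 162$.
The space $(I_C)_3$ has dimension~$175$, and the kernel of $(I_C)_3 \to H^0(\cN_C^\vee(3))$ is $\Ker(\Psi)$.
Therefore $\Delta_3(C) = 0$, and Lemma~\ref{lemma:sequence} gives $\Hom(I_L,R_L)_{-1} \cong H^0(\cN_C(-1))$.
In this $10$-dimensional space the elements that vanish in the fiber of $\cN_C(-1)$ at~$p_1$ form a subspace of dimension~$2$.

A non-zero $\varphi \in \Hom(I_L,R_L)_{-2}$ takes some quadric to~$1$.
Its multiples by linear forms vanishing at~$p_1$ would then give an $8$-dimensional space of such elements, which is impossible.
The summands of~\eqref{eq:tangent} with $j \ge 3$ vanish because $I_L$ is generated by quadrics.
\end{proof}

To verify~\eqref{eq:good-10} we use a graph curve, as Ciliberto, Harris and Miranda~\cite{CHM} did for the Wahl map.
Consider the generalized Petersen graph with vertices $u_m$, $v_m$, where $m \in \ZZ/9$, and oriented edges
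\begin{equation*}
a_m \colon u_{m-1} \to u_{m+1},
\qquad
b_m \colon v_{m+2} \to v_{m-2},
\qquad
s_m \colon u_m \to v_m.
\end{equation*}

\begin{lemma}
\label{lemma:graph}
The stable curve $C$ with rational components and this dual graph satisfies~\eqref{eq:good-10}.
\end{lemma}

\begin{proof}
Taking residues, we view the edges as vectors in $H^0(\omega_C)^\vee$.
They span this space and satisfy $s_m = a_{m-1} - a_{m+1} = b_{m-2} - b_{m+2}$.
Hence
\begin{equation*}
a_m = c + b_{m-1} + b_{m+1}
\end{equation*}
for a vector $c$ independent of~$m$, and $c,b_0,\dots,b_8$ is a basis.

Let $\beta \in \Ker(\Phi)$, considered as a skew form on $H^0(\omega_C)^\vee$.
Near a node $xy = 0$ write a section of $\omega_C$ as $f = f_0 + f_xx + f_yy + \dots$.
The coefficients of $dx$, $dy$ and $x\,dy = -y\,dx$ in $f\,df' - f'\,df$ are, up to non-zero factors,
the three minors formed from $(f_0,f_x,f_y)$ and $(f'_0,f'_x,f'_y)$.
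Since $\omega_C$ has degree~$1$ on each component, the span of the functionals $f_0,f_x,f_y$ contains the given edge and the four adjacent ones.
Thus $\beta$ vanishes on the span of any such five edges.

The edges $b_m$ give $\beta(b_i,b_j) = 0$ for $i-j \in \{\pm1,\pm4\}$.
The edges $s_m$ give $\beta(c + b_m,b_{m\pm2}) = 0$, hence
\begin{equation*}
\beta(c,b_m) = \beta(b_m,b_{m+2}) = -\beta(c,b_{m+2}).
\end{equation*}
As $9$ is odd, all these numbers vanish.
Finally, the edge $a_m$ gives $0 = \beta(a_{m-2},a_{m+2}) = \beta(b_{m-3},b_{m+3})$.
So $\beta = 0$.

A cubic in $\Ker(\Psi)$ is singular at the image of each node.
Hence it is a linear function on the degree~$3$ part of the quotient of $\CC[c,b_0,\dots,b_8]$ by the squares of all edges.
In this algebra
\begin{equation*}
b_m^2 = 0,
\qquad
b_mb_{m+4} = 0,
\qquad
c^2 + 2c(b_{m-1} + b_{m+1}) + 2b_{m-1}b_{m+1} = 0.
\end{equation*}
Multiplying the last relation by $b_{m\pm1}$ we see that $P = c^2b_m$ does not depend on~$m$ and that $cb_{m-1}b_{m+1} = -P/2$.
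Multiplying it by $c$ and by $b_{m+4}$ we get $c^3 = -3P$ and $cb_{m+1}b_{m+4} = -P/2$.
So the cubic monomials divisible by~$c$ lie in the span of $P$ and the nine monomials $cb_mb_{m+1}$.
The same holds for $b_ib_jb_k$ if two of the indices differ by $0$, $\pm2$ or~$\pm4$.
Only the three monomials $b_mb_{m+3}b_{m+6}$ remain, so the dimension is at most $1 + 9 + 3 = 13$.
\end{proof}

\section{Strata of genus at most 8 and of genus 10}
\label{section:not-9}

We call a stable curve {\sf good} if $g \le 9$ and its canonical map is an embedding onto a Mukai curve,
or if $g = 10$ and it satisfies~\eqref{eq:good-10}.
By~\S\ref{section:cones} this is an open condition, and a smooth good curve is not hyperelliptic.
In this section we find good curves in all non-hyperelliptic components (including those of genus~$9$) and then apply Corollary~\ref{corollary:criterion}.

\subsection{Unions of two elliptic curves}

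An {\sf elliptic pair} is a stable curve $C_0 = E_1 \cup E_2$ of genus~$g$ formed by two smooth curves of genus~$1$ meeting at $n$ points.
We denote by $H_2$ the divisor $E_1 \cap E_2$ on~$E_2$.

\begin{proposition}
\label{proposition:pair}
For each $5 \le g \le 10$ there is a good elliptic pair.
\end{proposition}

\begin{proof}
For $g \in \{5,6\}$ take two general hyperplane sections of a smooth del Pezzo surface of degree~$n$ in~$\PP^n$.
For $g = 10$ take the curve of Lemma~\ref{lemma:graph} and smooth the nodes $a_m$ and~$b_m$, keeping the nodes~$s_m$.

For $g \in \{7,8,9\}$ let $S$ be a K3 surface with $\Pic(S) = \ZZ E_1 \oplus \ZZ E_2$, where $E_i^2 = 0$ and $E_1 \cdot E_2 = n$.
There are no $(-2)$-classes, so we may assume that $|E_1|$ and $|E_2|$ are elliptic pencils that generate the effective cone.
By~\cite{SD} the class $H = E_1 + E_2$ embeds $S$ as an arithmetically Cohen--Macaulay surface with canonical curve sections.
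General members of the two pencils form an elliptic pair $C_0 \in |H|$.

We claim that a smooth $C \in |H|$ has no line bundle $\mathscr{L}$ with $h^0(\mathscr{L})\,h^1(\mathscr{L}) > g$; the argument follows Lazarsfeld~\cite{Laz}.
Otherwise choose $\mathscr{L}$ for which the product is maximal.
Then $\mathscr{L}$ and $\omega_C \otimes \mathscr{L}^{-1}$ are base point free.
The associated Lazarsfeld--Mukai bundle $\cF$ is globally generated of rank $h^0(\mathscr{L})$, with
\begin{equation*}
\mathrm{c}_1(\cF) = H,
\qquad
\mathrm{c}_2(\cF) = \deg(\mathscr{L}),
\qquad
H^0(\cF^\vee) = 0,
\qquad
\chi(\cF \otimes \cF^\vee) > 2.
\end{equation*}
So $\cF$ has a non-zero endomorphism with zero determinant.
Let $\cF_1$ be its image and $\cF_2$ its cokernel modulo torsion.
Both are torsion free quotients of~$\cF$.
If $\cF_i$ has rank~$s$, a general space $V$ of $s+1$ sections generates it outside a finite set, with kernel $\det(\cF_i)^{-1}$.
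Since $H^0(\cF_i^\vee) = 0$, we get an embedding $V^\vee \subset H^0(\det \cF_i)$.
On the other hand, $H - \mathrm{c}_1(\cF_1) - \mathrm{c}_1(\cF_2)$ is effective.
Hence the classes $\mathrm{c}_1(\cF_i)$ are $E_1$ and~$E_2$, and both ranks are~$1$.
Thus $h^0(\mathscr{L}) = 2$ and $\deg(\mathscr{L}) \ge E_1 \cdot E_2 = n$.
Then $h^1(\mathscr{L}) \le 2$, a contradiction.

By Theorem~\ref{theorem:mukai} the curve $C$ is a Mukai curve.
The curve $C_0$ is an extension of its hyperplane section $C \cap C_0$, so it is given by a vector $w \in W$ as in Proposition~\ref{proposition:mukai}\eqref{item:w}.
Since $C_0$ is not a cone, $w \notin L^\vee$.
Therefore $C_0$ is a Mukai curve.
\end{proof}

\begin{lemma}
\label{lemma:boundary}
Let $C_0$ be an elliptic pair and let $p_1,\dots,p_\ell \in E_2 \setminus E_1$ be distinct points with $\sum m_ip_i \sim 2H_2$.
Then $(C_0,p_1,\dots,p_\ell)$ lies in the closure of a component of $\cH_g(\mu)$.
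If all $m_i$ are even, this component is even if $\sum \frac{m_i}{2}p_i \sim H_2$ and odd otherwise.
\end{lemma}

\begin{proof}
Take a non-zero holomorphic differential on~$E_1$ and a differential on~$E_2$ with divisor $\sum m_ip_i - 2H_2$.
At each node the orders add up to~$-2$, so this is a twisted differential with $E_1$ on the upper level.
By~\cite[Theorem~1.3]{BCGGM} the marked curve lies in the closure of the stratum as soon as the global residue condition holds.
Here the condition says that the residues on~$E_2$ sum to zero, which is automatic.

Assume all $m_i$ are even and take a smoothing $(C_s,\Gamma_s,\omega_s)$ over a disc.
Near the marked sections the vertical part of the divisor of $\omega_s$ is a multiple of the central fiber.
After dividing $\omega_s$ by a power of~$s$, formula~\eqref{eq:residue} defines a form on $H^0(\omega_{C_s}|_{\Gamma_s})$ that is non-degenerate for all~$s$.
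The image $L_s$ of $H^0(\omega_{C_s})$ has dimension~$n$ for all~$s$, since $L_0 = H^0(E_2,H_2)$.
So the $L_s$ form a family of Lagrangian subspaces.
The sections vanishing on $\frac12\Gamma_s$ form another one, and the dimension of the intersection is constant modulo~$2$.
It equals $h^0(C_s,\frac12\Gamma_s) - 1$ for $s \ne 0$ and $h^0(E_2,H_2 - \frac12\Gamma_0)$ for $s = 0$.
\end{proof}

Markings as in the lemma exist on every elliptic pair, with either parity when all $m_i$ are even.
Indeed, we have to solve an equation $\sum c_ip_i \sim H'$, with positive integers~$c_i$ and a given divisor $H'$ of degree $\sum c_i$.
For $\ell \ge 2$ a general solution consists of distinct points outside~$E_1$, and $p_1$ is a general point of~$E_2$.
For $\ell = 1$ we have $c_1 = n$, so there are at least $n^2 - n$ choices of~$p_1$.

\begin{corollary}
\label{corollary:good}
For $3 \le g \le 10$ the general curve of every non-hyperelliptic component of $\cH_g(\mu)$ is good.
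\end{corollary}

\begin{proof}
For $g \le 4$ all smooth non-hyperelliptic curves are good.
For $g \ge 5$ apply Lemma~\ref{lemma:boundary} to the curve of Proposition~\ref{proposition:pair}.
We obtain a component whose general curve is good, and one of each parity if all $m_i$ are even.
By Theorem~\ref{theorem:kz}, up to renumbering these are all the non-hyperelliptic components.
\end{proof}

\subsection{Rationality of the strata}

\begin{theorem}
\label{theorem:not-9}
If $3 \le g \le 8$ or $g = 10$, every non-hyperelliptic component of $\cH_g(\mu)$ is defined over~$\QQ$ and $\QQ$-rational.
\end{theorem}

\begin{proof}
The general curve of the component is good by Corollary~\ref{corollary:good}.
So the inequality of Corollary~\ref{corollary:criterion} holds by Proposition~\ref{proposition:mukai}\eqref{item:tau} or Proposition~\ref{proposition:10}.
\end{proof}

The following by-product will be needed for genus~$9$.

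\begin{corollary}
\label{corollary:gr26}
Let $g = 8$.
For any $\mu$ and for general $L$ in either component of~$\bO$, the scheme $\Gamma_L \subset \PP^6$ is a linear section of $\Gr(2,6)$.
\end{corollary}

\begin{proof}
By Corollary~\ref{corollary:criterion} each non-hyperelliptic component of the stratum gives the claim for one component of~$\bO$.
If some $m_i$ is odd, a sign change in~$G$ swaps the components of~$\bO$.
Otherwise they are distinguished by the parity of $\dim(L \cap I) = h^0(\frac12\Gamma) - 1$, and we have seen that both parities occur.
\end{proof}

\section{Strata of genus 9}

In this section $g = 9$ and $m := m_1 \ge 2$; we write $t = t_1$.
We describe the subvariety $D \subset \bO^+$ of Theorem~\ref{theorem:criterion} by projecting from~$p_1$.

\subsection{The statement}

First we choose the numbering of the zeros.
Let $C_0 \subset \LGr(3,6)$ be a good elliptic pair.
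The span of~$E_2$ has dimension~$8$ in the $14$-dimensional symplectic space $(W,\Omega)$, so it is not isotropic.
Hence the kernel of the restriction of~$\Omega$ to this span contains at most $8$ points of~$E_2$.
As $n^2 - n > 8$, we can choose the marking in Lemma~\ref{lemma:boundary}, with any prescribed parity, so that $p_1$ is not in the kernel.
By Theorem~\ref{theorem:kz} it suffices to treat a component $\cH$ whose closure contains such a marked curve.
The span of $\sum m_ip_i$ on $C_0$ is the span of~$E_2$.
So, by the smoothness in Proposition~\ref{proposition:mukai}, a general curve in~$\cH$ has a presentation as a Mukai curve such that
\begin{equation}
\label{eq:kernel}
p_1 \notin \Ker(\Omega|_{L^\vee}).
\end{equation}

Let $Y$ and $D \subset \bO^+$ be associated with~$\cH$ as in Theorem~\ref{theorem:criterion}.
Consider the map~\eqref{eq:reduction} for the ideal $I_1 = (t^{m-1})$ of the first factor of~$A$, and denote it by
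\begin{equation*}
\sigma \colon \bO^+ \dashrightarrow \bar\bO^+.
\end{equation*}
Division by~$t$ in the first factor identifies $I_1^\perp/I_1$ with the quadratic space of the partition $(m-2,m_2,\dots,m_\ell)$ of~$14$, where a zero part is omitted.
For $L \in \sigma^{-1}(\bar L)$, the first components of the elements of $L \cap I_1^\perp \cong \bar L$, divided by~$t$, give a jet
\begin{equation}
\label{eq:jet}
\xi(t) = e_0 + e_1t + \dots + e_{m-3}t^{m-3} + x\,t^{m-2} \in \bar L^\vee \otimes \CC[t]/(t^{m-1}).
\end{equation}
The vectors $e_j$ depend only on~$\bar L$, and $x \in \bar L^\vee$ is an affine coordinate on the fiber $\sigma^{-1}(\bar L) \cong \mathbb{A}^7$.

\begin{theorem}
\label{theorem:9}
The subvariety $D \subset \bO^+$ is a divisor that dominates $\bar\bO^+$.
Its general fiber is an irreducible cubic hypersurface if $m = 2$ and an irreducible quadric if $m \ge 3$.
Moreover, $D$ is $G^+$-invariant and defined over~$\QQ$, and the extension $\QQ(\bar\bO^+) \subset \QQ(D)$ is triangular for~$G^+(\QQ)$.
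\end{theorem}

\subsection{The proof}

\begin{lemma}
\label{lemma:dominant}
We have $\dim(D) = 27$ and $\tau(L) = 14$ for general $L \in D$.
The map $\sigma|_D$ is dominant.
\end{lemma}

\begin{proof}
For a general point $(L,J) \in Y$ we have $\cE_L \cong W$ by Proposition~\ref{proposition:mukai}\eqref{item:w}.
This point lies on no other component of $\cE^\sm$, so $Y$ contains the irreducible set $\cE_L \cap \cE^\sm$.
Hence $\dim(D) = 41 - 14 = \dim(\bO) - 1$.

Let $C$ be the corresponding curve and let $\kappa \in \wedge^2H^0(K_C)$ be the restriction of~$\Omega$ to its span.
The tangent lines of~$C$ are isotropic, so $\kappa$ lies in the kernel of the Wahl map~$\Phi$.
We claim that its image $\bar\kappa \in \wedge^2L = T_L^\vee\bO$ annihilates the tangent space to~$D$.

By generic smoothness every tangent vector to~$D$ comes from a family $C_s$ in~$Y$.
For a vector field $\partial$ on the total space and relative differentials $\eta = f\theta$ and $\eta' = f'\theta$, the expression
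\begin{equation*}
\Phi_\partial(\eta \wedge \eta') = (f\,\partial f' - f'\,\partial f)\,\theta^2
\end{equation*}
does not depend on the local generator~$\theta$.
Extend $t_i$ to a relative coordinate near~$p_i$, and let $\partial_i$ be the lift of $\partial/\partial s$ that kills~$t_i$.
Up to a non-zero constant the tangent vector is the skew form
\begin{equation*}
\eta \wedge \eta' \longmapsto \sum_i \Res_{p_i} \bigl(\Phi_{\partial_i}(\eta \wedge \eta')/\omega\bigr).
\end{equation*}
Choose a rational lift $\partial$ of $\partial/\partial s$ along~$C$ that is regular on the affine curve $C \setminus \Gamma$.
The residues of $\Phi_\partial(\eta \wedge \eta')/\omega$ at the points~$p_i$ sum to zero, so we may replace $\partial_i$ by $\partial_i - \partial$.
This field is vertical, hence $\Phi_{\partial_i - \partial}$ factors through~$\Phi$ and kills~$\kappa$.
The claim follows.

The tangent space to the fiber of~$\sigma$ at~$L$ is $p_1 \wedge L^\vee \subset \wedge^2L^\vee$.
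By~\eqref{eq:kernel} it is not annihilated by~$\bar\kappa$.
So the fiber is transverse to the divisor~$D$, and $\sigma|_D$ is dominant.
\end{proof}

Let $\bar L \in \bar\bO^+$ be general.
By Corollary~\ref{corollary:gr26} we have $\bar\Gamma := \Gamma_{\bar L} = \Gr(2,6) \cap \PP(\bar L^\vee)$.
Let $F$ be the restriction of the Pfaffian cubic to $\bar L^\vee$; we use the same letter for its polarization.
Expanding the Pfaffian with respect to a non-zero entry, we see that near each point of~$\bar\Gamma$, up to a unit,
\begin{equation}
\label{eq:pfaffian}
F = Q(y_1,\dots,y_6),
\end{equation}
where $Q$ is a non-degenerate quadratic form and the $y_a$ generate the ideal of~$\bar\Gamma$.
Since $\bar\Gamma$ is curvilinear, the differential $dy$ has rank $5$ or~$6$.
So the tangent cone of~$F$ at this point is a quadric of rank at least~$4$.

If $m \ge 3$, then $[e_0] \in \bar\Gamma$.
Substituting the jet~\eqref{eq:jet} into the local equations at this point we get
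\begin{equation*}
y(\xi(t)) \equiv \nu(x)\,t^{m-2} \pmod{t^{m-1}},
\end{equation*}
where $\nu \colon \bar L^\vee \to \CC^6$ is an affine map with linear part~$dy$.
We set
\begin{equation*}
P(x) =
\begin{cases}
F(x), & \text{if $m = 2$},\\
Q(\nu(x)), & \text{if $m \ge 3$}.
\end{cases}
\end{equation*}

\begin{lemma}
\label{lemma:equation}
The polynomial $P$ is irreducible.
It vanishes at every $L \in \sigma^{-1}(\bar L)$ that has a smooth extension.
\end{lemma}

\begin{proof}
For $m \ge 3$ the quadratic part of~$P$ has rank at least~$4$.
Let $m = 2$ and suppose $F$ is the product of a linear and a quadratic form.
The tangent cones at the points of~$\bar\Gamma$ are irreducible, so the linear form does not vanish there.
By~\eqref{eq:pfaffian} the partial derivatives of the quadratic form then vanish on the scheme~$\bar\Gamma$.
This is impossible, because $\bar\Gamma$ spans $\PP(\bar L^\vee)$.

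Let $C$ be a smooth extension of~$L$.
Lifting $\bar L \cong L \cap I_1^\perp$ to $H^0(K_C(-p_1))$ we get a differential $\eta$ with values in~$\bar L^\vee$.
Consider the rational $1$-form $F(\eta)/\omega^2$.
For $i \ge 2$ the cubic differential $F(\eta)$ vanishes at~$p_i$ to order at least $2m_i$ by~\eqref{eq:pfaffian}, so the only possible pole is at~$p_1$.
There $\eta \equiv t\,\xi(t) \pmod{t^m}$, hence up to a unit
\begin{equation*}
F(\eta) = P(x)\,t^{2m-1} + \text{terms of higher order}.
\end{equation*}
So the pole is at most simple, with residue a non-zero multiple of $P(x)$.
The residue theorem gives $P(x) = 0$.
\end{proof}

If $\ell \ge 2$, let $e \in \bar L^\vee$ be a vector representing the point $p_2 \in \bar\Gamma$.
If $\ell = 1$, so that $m = 16$, let $e = e_2$.

\begin{lemma}
\label{lemma:linear}
The polynomial $P$ has degree exactly~$1$ in the direction of~$e$.
If $m \ge 4$, it is constant in the directions of $e_0$ and~$e_1$.
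\end{lemma}

\begin{proof}
For $m = 2$ this holds because $p_2$ is a point of multiplicity~$2$ on the cubic.

Let $m \ge 3$.
The kernel of $dy$ is $\langle e_0 \rangle$ if $m = 3$ and $\langle e_0,e_1 \rangle$ if $m \ge 4$, which proves the second claim.
The image of $\nu$ spans~$\CC^6$.
Indeed, for $m = 3$ the map $\nu$ is surjective.
For $m \ge 4$ its image is an affine hyperplane, and $\nu(x) = 0$ would mean that $\bar\Gamma$ has length at least $m-1$ at~$[e_0]$, whereas this length is $m-2$.
Since $Q$ is non-degenerate, it remains to show that $dy(e) \ne 0$ and $Q(dy(e)) = 0$.

The finite scheme $\bar\Gamma$ is cut out by quadrics, so no subscheme of length~$3$ in it is collinear.
This gives $dy(e) \ne 0$.
Next, $Q(dy(e))$ is a multiple of $F(e_0,e,e)$.
For $\ell \ge 2$ this number is zero because $F$ is singular at~$p_2$.
For $\ell = 1$ we use that the partial derivatives of~$F$ vanish on~$\bar\Gamma$, so that $F(\xi(t),\xi(t),-) \equiv 0 \pmod{t^{14}}$.
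The coefficients of $t$, $t^2$ and $t^3$ give
\begin{equation*}
F(e_0,e_1,-) = 0,
\quad
2F(e_0,e_2,-) = -F(e_1,e_1,-),
\quad
F(e_1,e_2,-) = -F(e_0,e_3,-).
\end{equation*}
Therefore $2F(e_0,e_2,e_2) = -F(e_1,e_1,e_2) = F(e_0,e_1,e_3) = 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:9}}]
By Lemmas~\ref{lemma:dominant} and~\ref{lemma:equation} the general fiber of $D \dashrightarrow \bar\bO^+$ is the hypersurface $P = 0$.
The same lemmas show that $D$ is the only prime divisor in $\bO^+$ that dominates $\bar\bO^+$ and whose general point has a smooth extension.
Hence $D$ is $G^+$-invariant and defined over~$\QQ$.

Let $K = \QQ(\bar\bO^+)$ and let $\bar L$ be the generic point.
If $\ell \ge 2$, the line $\langle e \rangle \subset \bar L^\vee$ is $G^+(\QQ)$-invariant.
If $\ell = 1$, the flag $\langle e_0 \rangle \subset \langle e_0,e_1 \rangle \subset \langle e_0,e_1,e_2 \rangle$ is invariant.
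In both cases complete it to an invariant flag, and choose affine coordinates $x_1,\dots,x_7$ on the generic fiber of~$\sigma$
such that $x_1,\dots,x_j$ are constant along the subspace of dimension $7-j$ of the flag.
The action on these coordinates is triangular.

By Lemma~\ref{lemma:linear}, for $\ell \ge 2$ the equation of~$D$ expresses $x_7$ as a rational function of $x_1,\dots,x_6$.
For $\ell = 1$ it expresses $x_5$ as a rational function of $x_1,\dots,x_4$.
In either case the other six coordinates exhibit $\QQ(D)$ as a triangular extension of~$K$.
\end{proof}

\subsection{Consequences for the strata}

The next corollary completes the proof of Theorem~\ref{theorem:main}.

\begin{corollary}
\label{corollary:9}
If $\mu \ne (1^{16})$, every non-hyperelliptic component of $\cH_9(\mu)$ is defined over~$\QQ$ and $\QQ$-rational.
\end{corollary}

\begin{proof}
Renumbering of the zeros is defined over~$\QQ$, so we may assume that $m_1 \ge 2$ and that the component is the one chosen above.
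Assumptions~\eqref{ass:tau} and~\eqref{ass:d} of Theorem~\ref{theorem:criterion} hold by Lemma~\ref{lemma:dominant} and Theorem~\ref{theorem:9}.
Consider the tower
\begin{equation*}
\QQ \subset \QQ(\bar\bO^+)^{G^+} \subset \QQ(D)^{G^+} \subset \QQ(\cH).
\end{equation*}
The first extension is purely transcendental by Lemma~\ref{lemma:base},
the second by Theorem~\ref{theorem:9} and Lemma~\ref{lemma:miyata},
and the third by Theorem~\ref{theorem:criterion}.
\end{proof}

\end{document}
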